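\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}

\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Impart}{Im}
\DeclareMathOperator{\Repart}{Re}
\renewcommand{\Im}{\Impart}
\renewcommand{\Re}{\Repart}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}

\title{The semiclassical limit of the focusing nonlinear Schr\"odinger equation with sech initial data, for all times}
\author{Claude}
\date{Autonomous unpublished manuscript}

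\begin{document}
\maketitle

\begin{abstract}
We consider the focusing nonlinear Schr\"odinger equation with a small dispersion parameter $\eps$ and initial value $\sech x$. We prove that the mass density has a weak limit as $\eps\to0$ at every time, regardless of how many caustics have formed. The limit is given by an extremal problem for subharmonic functions, whose solution is characterized by an extension of the $S$-property. For $\eps=1/N$, when the solution is an $N$-soliton, we also show that its amplitude is at most $C(1+|t|)$, and that at every point $(x,t)$ its limits on the scale $\eps$ are finite gap solutions. Their Riemann surface depends only on $(x,t)$ and has genus at most $C(1+|t|)$.
\end{abstract}

\section{Introduction}

\subsection{The semiclassical limit}

This paper is about the behavior as $\eps\downarrow0$ of the solution $\psi=\psi_\eps(x,t)$ of
\begin{equation}\label{E:NLS}
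 i\eps\psi_t+\frac{\eps^2}{2}\psi_{xx}+|\psi|^2\psi=0,\qquad \psi(x,0)=\sech x .
\end{equation}
Any other amplitude and width of the initial pulse reduce to this case by scaling.

For the Korteweg--de Vries equation, Lax and Levermore \cite{LL} showed that the small dispersion limit exists in the weak sense for all times and is governed by an extremal problem of potential theory. Their theory extends to the defocusing Schr\"odinger equation \cite{JLM} and to the odd flows of the focusing hierarchy \cite{EJLM}. It rests on expanding a determinant into positive terms and keeping the largest one. For \eqref{E:NLS} the terms oscillate when $t\ne0$, and the method does not apply.

Problem \eqref{E:NLS} is the standard test case for the focusing equation. Computations \cite{MK,LM} show a smooth region in the $(x,t)$-plane, followed by regions of more and more complicated oscillations, which are separated by curves called caustics. Three basic questions arise. Does $|\psi_\eps|^2$ have a weak limit at every time? Do the oscillations remain bounded as $\eps\to0$? Are they everywhere of finite gap type? We answer the first question in the affirmative, and we do the same for the other two along the sequence $\eps=1/N$.

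\subsection{Scattering data}\label{s:scattering}

We recall some standard facts, see \cite{FT,SY}. The solution is a Schwartz function of $x$, and $\int_\R|\psi|^2dx=2$. Put
\[
 M_\eps(x,t)=\int_{-\infty}^x|\psi_\eps(x',t)|^2\,dx' .
\]
With $\sigma_2,\sigma_3$ denoting the usual Pauli matrices, the equation in \eqref{E:NLS} is the compatibility condition of $\eps f_x=\mathcal Uf$ and $\eps f_t=\mathcal Vf$, where
\begin{equation}\label{E:Lax}
 \mathcal U=z\sigma_3+\begin{pmatrix}0&\psi\\-\bar\psi&0\end{pmatrix},\qquad
 \mathcal V=iz\,\mathcal U+\frac i2\begin{pmatrix}|\psi|^2&\eps\psi_x\\ \eps\bar\psi_x&-|\psi|^2\end{pmatrix}.
\end{equation}
The usual spectral parameter is $iz$. We write $z=s+iy$ and $\HH=\{s>0\}$.

Let $\theta(z)=xz+itz^2$. The Jost solutions $f^-=e^{\theta/\eps}m^-$ and $f^+=e^{-\theta/\eps}m^+$ solve both linear equations. They are normalized by $m^-\to(1,0)^T$ as $x\to-\infty$ and $m^+\to(0,1)^T$ as $x\to+\infty$. The matrix $\Theta=(m^-,m^+)$ is analytic in $\HH$ and continuous in $\overline\HH$. For fixed $\eps$, as $z\to\infty$ in $\overline\HH$, we have $\Theta\to I$ and
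\begin{equation}\label{E:expansion}
 \Theta_{11}=1-\frac{M_\eps}{2\eps z}+O(z^{-2}),\qquad
 \Theta_{22}=1-\frac{2-M_\eps}{2\eps z}+O(z^{-2}).
\end{equation}
Since $\eps\partial_x\|m^-\|^2=-4s|m^-_2|^2$ and $\eps\partial_x\|m^+\|^2=4s|m^+_1|^2$, we have
\begin{equation}\label{E:contractive}
 \|m^\pm\|\le1\ \text{ in }\HH,\qquad \|m^\pm\|=1\ \text{ on }i\R .
\end{equation}

Satsuma and Yajima \cite{SY} found that
\begin{equation}\label{E:a}
 \det\Theta=a(z)=\frac{\Gamma(\frac12+\frac z\eps)^2}{\Gamma(\frac12+\frac{z+1}\eps)\,\Gamma(\frac12+\frac{z-1}\eps)} .
\end{equation}
The zeros of $a$ in $\HH$ (the eigenvalues) are simple. They are the positive ones among the numbers $z_j=1-\eps(j+\frac12)$, $j\ge0$, and at these points
\begin{equation}\label{E:norming}
 f^-(z_j)=(-1)^{j+1}f^+(z_j)\qquad\text{for all }x,t .
\end{equation}
By Stirling's formula, $\eps\log|a|\to-G$ on $\HH\setminus(0,1]$, and hence also in $L^1_{\rm loc}(\HH)$, where
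\begin{equation}\label{E:G}
 G(z)=\int_0^1\log\left|\frac{z+\eta}{z-\eta}\right|d\eta .
\end{equation}
This function is continuous and vanishes on $i\R$ and at infinity. In $\HH$ its Laplacian is $-2\pi$ times the length measure on $(0,1)$.

\subsection{Contours in the complex plane}

Kamvissis, McLaughlin and Miller \cite{KMM} turned the conditions \eqref{E:norming}, for $\eps=1/N$, into a Riemann--Hilbert problem on a contour around the eigenvalues. They obtained theta function asymptotics at those $(x,t)$ for which a suitable contour with finitely many bands exists. This hypothesis is known as the finite gap ansatz. They verified it for small times and studied the first caustic. Kamvissis and Rakhmanov \cite{KR} solved the associated max-min problem, and showed that its solution is an $S$-curve under additional conditions on how it meets the segment of eigenvalues; see \cite{Kam} for a further discussion of these conditions.

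Lyng and Miller \cite{LM} discovered that the second caustic comes from the discreteness of the eigenvalues. The signs in \eqref{E:norming} can be interpolated by many exponential functions, and the analysis requires more than one of them. Tovbis, Venakides and Zhou \cite{TVZ} treated related initial data with a rapidly varying phase. Their results are global in time when there are no eigenvalues, but not when eigenvalues are present. The neighborhood of the first breaking point is described in \cite{BT}. To our knowledge, none of the three questions above has been answered for \eqref{E:NLS} at arbitrary times.

\subsection{The $S$-property}

A contour has the $S$-property in an external field if the total potential of its equilibrium measure has the same normal derivative on both sides of the support. The notion is due to Stahl \cite{Stahl} and Gonchar and Rakhmanov \cite{GR}. Our interest in it comes from the way in which Dea\~no, Huybrechs and Kuijlaars \cite{DHK} use it for the oscillatory weight $e^{iz^3}$. There the contour is free to move, and the $S$-property selects its position. The same property makes $Q=(\frac12V'-g')^2$ an entire function, whose zeros of odd order are the endpoints of the support.

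Both statements have analogues for the oscillatory discrete weight in \eqref{E:norming}. Here the interpolant is free as well as the contour. We therefore work with all interpolants that are rational in one exponential function, and we attach a potential to each of them. The $S$-property becomes an identity between these potentials, which can be proved without knowing the shape of the contours. The function $Q$ then involves a hyperbolic cosine.

Several other ideas are borrowed. We use a theorem from the potential theoretic approach to value distribution of Eremenko and Sodin \cite{ES,EFS}, Minkowski's argument in a function field, as in \cite{Mahler}, and Tolsa's estimates for analytic capacity \cite{Tolsa,TolsaBook}. Our extremal problem is an ultrametric analogue of the envelopes of norms in \cite{CS}, and ultrametric limits appear in WKB theory in \cite{KNPS}. Shifting the spectral variable by one lattice step is a known device for discrete orthogonal polynomials and log-gases \cite{Borodin,BGG}.

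\subsection{Outline of the paper}

The results are stated in Section \ref{s:results} and proved in Sections \ref{s:proof1}--\ref{s:proof3}.
\begin{itemize}
\item For every $(x,t)$ there is exactly one family of potentials with the $S$-property, see Theorem \ref{T:S}.
\item This family gives the weak limit of the mass and momentum densities, see Theorem \ref{T:limit}.
\item For $\eps=1/N$ the solutions are uniformly bounded on bounded time intervals. Their local limits are finite gap solutions associated with the curve $w^2=Q(z)$, see Theorem \ref{T:gap}.
\end{itemize}

\section{Statement of results}\label{s:results}

\subsection{Families with the $S$-property}

Let $q$ be an indeterminate, which will stand for $e^{2\pi i(z-z_0)/\eps}$. Put $\cL=\mathbb Q[q,q^{-1}]$ and $K=\mathbb Q(q)$. For $\alpha\in K\setminus\{0\}$, let $\ord\alpha$ be the order of its zero at $q=0$ and $\deg\alpha$ the order of its pole at $q=\infty$. Both may be negative. Define
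\[
 \ell_\alpha(z)=\begin{cases}-2\pi y\,\ord\alpha,& y\ge0,\\ -2\pi y\,\deg\alpha,& y\le0.\end{cases}
\]
We write $e_1,e_2$ for the standard basis of $K^2$ and $[\lambda,\mu]$ for the determinant of $\lambda,\mu\in K^2$. The set
\[
 \Lambda=\{(\alpha,\beta)\in\cL^2:\ \alpha(1)=\beta(1)\}
\]
is a free $\cL$-module with basis $(1,1)$, $(0,1-q)$. Finally, for fixed $(x,t)\in\R^2$, put
\[
 V(z)=\theta(z)-\tfrac12\pi iz .
\]

\begin{definition}\label{D:S}
A family of functions $u_\lambda:\HH\to[-\infty,\infty)$, indexed by $\lambda\in K^2\setminus\{0\}$, is admissible if
\begin{itemize}
\item[\rm(A1)] $u_\lambda$ is subharmonic for $\lambda\in\cL^2$, and $u_\lambda+G$ is subharmonic for $\lambda\in\Lambda$;
\item[\rm(A2)] $u_{\alpha\lambda}=\ell_\alpha+u_\lambda$ and $u_{\lambda+\mu}\le\max(u_\lambda,u_\mu)$, whenever the indices are nonzero;
\item[\rm(A3)] $u_{e_1}\le\Re V$ and $u_{e_2}\le-\Re V$.
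\end{itemize}
Its defect is the function
\begin{equation}\label{E:defect}
 D=\inf_{[\lambda,\mu]\ne0}F_{\lambda,\mu},\qquad F_{\lambda,\mu}=u_\lambda+u_\mu-\ell_{[\lambda,\mu]}+G .
\end{equation}
The family has the $S$-property if $D=0$ on $\HH\setminus\R$.
\end{definition}

Note that $F_{\lambda,\mu}$ depends only on the lines $K\lambda$ and $K\mu$.

\begin{theorem}\label{T:S}
For every $(x,t)\in\R^2$ there is exactly one admissible family with the $S$-property. It is the largest admissible family.
\end{theorem}

For this family we put
\begin{equation}\label{E:upm}
 u^-=u_{e_1}-\Re V,\qquad u^+=u_{e_2}+\Re V .
\end{equation}
Then $u^\pm\le0$ and $u^-+u^+\ge-G$, so that $-u^\pm$ are Green potentials in $\HH$.

To see the relation with the classical notion, suppose that in some disk in $\HH\setminus\R$ the infimum in \eqref{E:defect} is attained by $e_2$ and $\mu=(1,q^n)$. The subharmonic functions $u_{e_2}$ and $u_\mu$ add up to $-G$, so both are harmonic in the disk. From (A2) and $F_{e_1,e_2},F_{e_1,\mu}\ge0$ we get $u_{e_1}=\max(u_\mu,u_{e_2}-2\pi ny)$. That is,
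\[
 2u^-+\bigl(2\Re V+2\pi ny+G\bigr)=|H|,\qquad H=u_\mu-u_{e_2}+2\pi ny .
\]
Hence in this disk the measure $\Delta u^-$ lives on the set $H=0$, which consists of trajectories of the quadratic differential $-(\partial_zH)^2dz^2$ unless $H$ is constant. The total potential on the left vanishes on these arcs and has equal normal derivatives on their two sides. Definition \ref{D:S} allows the pair $(\lambda,\mu)$, and with it the external field, to change from place to place.

\subsection{The weak limit}

\begin{theorem}\label{T:limit}
The following hold as $\eps\downarrow0$.
\begin{itemize}
\item[\rm(a)] For every $(x,t)\in\R^2$ we have $\eps\log\|m^\pm\|\to u^\pm$ in $L^1_{\rm loc}(\HH)$.
\item[\rm(b)] Uniformly for $(x,t)$ in compact subsets of $\R^2$,
\begin{equation}\label{E:M}
 \int_{-\infty}^x|\psi_\eps(x',t)|^2\,dx'\ \longrightarrow\ M(x,t):=-\frac2\pi\lim_{s\to\infty}\int_\R u^-(s+iy)\,dy .
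\end{equation}
\end{itemize}
\end{theorem}

In particular $|\psi_\eps(\cdot,t)|^2\to\partial_xM(\cdot,t)$ in the sense of distributions, for every $t$. Since $\partial_tM_\eps=-\eps\Im(\bar\psi\psi_x)$, the momentum density tends to $-\partial_tM$ in the sense of distributions on $\R^2$.

\subsection{Finite gap structure}

A smooth solution $\tilde\psi(X,T)$ of the Schr\"odinger equation with $\eps=1$ is a \emph{finite gap solution} if there is a traceless matrix polynomial $\Pi(z;X,T)=\sigma_3z^d+\cdots$ such that
\begin{equation}\label{E:finitegap}
 \Pi_X=\mathcal U\Pi-\Pi\,\mathcal U,\qquad \Pi_T=\mathcal V\Pi-\Pi\mathcal V ,
\end{equation}
where $\mathcal U,\mathcal V$ are formed from $\tilde\psi$. The polynomial $R=-\det\Pi$ does not depend on $X,T$, and $w^2=R(z)$ is the spectral curve. We allow $R$ to have multiple zeros, so that solitons and breathers on a finite gap background are included. The case $d=0$ is the zero solution.

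\begin{theorem}\label{T:gap}
There is an absolute constant $C$ such that the following hold for all $(x,t)\in\R^2$.
\begin{itemize}
\item[\rm(a)] For every integer $N\ge1$ we have $|\psi_{1/N}(x,t)|\le C(1+|t|)$.
\item[\rm(b)] There is a function $g(z)=\frac{1-M(x,t)}{2z}+O(z^{-2})$, analytic at infinity, such that $\Re g=\frac12(u^--u^+)$ for large $z\in\HH$. The function
\begin{equation}\label{E:Q}
 Q(z)=(z^2-1)\cosh^2\bigl(x+2itz+g'(z)\bigr)
\end{equation}
extends to an entire function. It has at most $C(1+|t|)$ zeros of odd order, and they lie in $|z|\le C$.
\item[\rm(c)] The functions $(X,T)\mapsto\psi_{1/N}(x+X/N,\,t+T/N)$ form a relatively compact sequence in $C^\infty(\R^2)$. Every subsequential limit as $N\to\infty$ is a finite gap solution, with $\deg R\le C(1+|t|)$ and $Q=k^2R$ for an entire function $k$.
\end{itemize}
\end{theorem}

Thus the branch points of the spectral curve are the zeros of odd order of $Q$. They are determined by Theorem \ref{T:S} and do not depend on the subsequence.

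As an illustration, take $t=0$. Then $Q$ is a quadratic polynomial and $M=1+\tanh x$. Expanding \eqref{E:Q} at infinity gives $Q=z^2\cosh^2x-1$. Its zeros $\pm\sech x$ are the branch points of a plane wave of amplitude $\sech x$.

\section{Proof of Theorem \ref{T:S}}\label{s:proof1}

\subsection{Limits of Jost solutions}

\begin{lemma}\label{L:limits}
Let $\eps_n\downarrow0$ and $(x_n,t_n)\to(x,t)$. Along a subsequence, the functions $\eps_n\log\|m^\pm(\cdot\,;x_n,t_n)\|$ converge in $L^1_{\rm loc}(\HH)$ to the functions \eqref{E:upm} of an admissible family for $(x,t)$ that satisfies $D\ge0$ in $\HH$.
\end{lemma}

\begin{proof}
We drop the index $n$. Let $E(z)=ie^{\pi i(z-z_0)/(2\eps)}$ and substitute $q=E^4$. Then $E(z_j)^2=(-1)^{j+1}$, $q(z_j)=1$ and $|q|=e^{-2\pi y/\eps}$. Hence $\eps\log|\alpha(q)|\to\ell_\alpha$ off the real axis. For nonzero $\lambda=(\alpha,\beta)\in\cL^2$ put
\[
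 Y_\lambda=\alpha(q)E^{-1}f^--\beta(q)Ef^+ .
\]
We have $\eps\log\|Y_{e_1}\|=\Re V+\eps\log\|m^-\|$ and $\eps\log\|Y_{e_2}\|=-\Re V+\eps\log\|m^+\|$, with $V$ taken at $(x_n,t_n)$. By \eqref{E:contractive}, each sequence of subharmonic functions $\eps\log\|Y_\lambda\|$ is locally uniformly bounded above. Moreover
\begin{equation}\label{E:hadamard}
 \|Y_\lambda\|\,\|Y_\mu\|\ge|\det(Y_\lambda,Y_\mu)|=\bigl|[\lambda,\mu](q)\bigr|\,|a| ,
\end{equation}
so no subsequence tends to $-\infty$ locally uniformly. The set $\cL^2$ is countable. By the compactness theorem for subharmonic functions \cite[Section 3.2]{Hormander}, we may assume that $\eps\log\|Y_\lambda\|\to u_\lambda$ in $L^1_{\rm loc}$ and almost everywhere for every $\lambda$, with $u_\lambda$ subharmonic.

If $\lambda\in\Lambda$, then $Y_\lambda/a$ is analytic in $\HH$ by \eqref{E:norming}. This gives the second part of (A1). The triangle inequality, \eqref{E:contractive} and \eqref{E:hadamard} give (A2), (A3) and $F_{\lambda,\mu}\ge0$ almost everywhere. These relations then hold everywhere, since each function involved is the limit of its means over small disks. We extend the family to $K^2$ by $u_{\lambda/\alpha}=u_\lambda-\ell_\alpha$.
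\end{proof}

The main step is the following.

\begin{proposition}\label{P:main}
An admissible family with $D\ge0$ in $\HH$ has the $S$-property.
\end{proposition}

In Sections \ref{s:finite}--\ref{s:end} we fix such a family. Its members are locally bounded above, and therefore also below, because $D\ge0$.

\subsection{Finite minima}\label{s:finite}

Cramer's rule $[\lambda,\mu]\xi=[\xi,\mu]\lambda+[\lambda,\xi]\mu$ and (A2) show that $\min(F_{\xi,\lambda},F_{\xi,\mu})\le F_{\lambda,\mu}$ for pairwise independent $\xi,\lambda,\mu$. Hence
\begin{equation}\label{E:exchange}
 D=\inf_{\mu\notin K\xi}F_{\xi,\mu}\qquad\text{for each fixed }\xi\ne0 .
\end{equation}
We use this with $\xi=e_2$. For $r\in K$ and a nonempty set $\cF\subset K$ put
\[
 F_r=u_{e_2}+u_{(1,r)}+G,\qquad D_\cF=\inf_{r\in\cF}F_r ,
\]
so that $D=D_K$. For $n\ge1$, let $K_n$ be the set of quotients of two polynomials in $\mathbb Q[q]$ of degree at most $n$. We denote the length measure on the positive real axis by $ds$.

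\begin{theorem}[Eremenko--Fuglede--Sodin \cite{EFS}]\label{T:EFS}
Let $w_1,\dots,w_m$ be subharmonic in a plane domain. If $\min(w_i,w_j)$ is subharmonic for all $i,j$, then $\min(w_1,\dots,w_m)$ is subharmonic.
\end{theorem}

As in \cite{ES}, this has the following consequence. Suppose that $w_1,w_2,w_3$ are subharmonic, and that their maximum $w$ is attained at least twice at every point. Then $\min(w+w_i,w+w_j)=w_i+w_j$ for $i\ne j$, and therefore
\begin{equation}\label{E:maxmin}
 \max(w_1,w_2,w_3)+\min(w_1,w_2,w_3)\ \text{ is subharmonic.}
\end{equation}

\begin{lemma}\label{L:finite}
If $\cF\subset K_n$ is finite, then $D_\cF$ is subharmonic in $\HH\setminus\R$, and $\Delta D_\cF\ge-14\pi n\,ds$ in $\HH$.
\end{lemma}

\begin{proof}
If $\alpha$ is a polynomial of degree at most $n$, then $\ell_\alpha$ and $\pi n|y|-\ell_\alpha$ are convex. So for distinct $r,r'\in K_n$ the functions $u_{(1,r)}+\pi n|y|$ and $2\pi n|y|\pm\ell_{r-r'}$ are subharmonic. By (A2), the maximum of
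\[
 u_{(1,r)},\qquad u_{(1,r')},\qquad u_{e_2}+\ell_{r-r'}
\]
is attained at least twice at every point. Thus the sum of their maximum and their minimum is $u_{e_2}+\ell_{r-r'}+\min(u_{(1,r)},u_{(1,r')})$. Add $2\pi n|y|$ to each of the three functions, apply \eqref{E:maxmin}, and then add $2\pi n|y|-\ell_{r-r'}$. We find that
\[
 u_{e_2}+\min(u_{(1,r)},u_{(1,r')})+6\pi n|y|
\]
is subharmonic. By Theorem \ref{T:EFS}, so is $D_\cF-G+6\pi n|y|$. The lemma follows from $\Delta|y|=2\,ds$ and $\Delta G\ge-2\pi\,ds$.
\end{proof}

It remains to show that no negative mass survives on the real axis when $\cF$ increases to $K$.

\subsection{Normal derivatives on the real axis}

\begin{lemma}\label{L:blowup}
Let $w$ be a difference of two locally bounded subharmonic functions in $\HH$. For almost every $s>0$ there are real numbers $c$, $\partial_+w(s)$, $\partial_-w(s)$ such that, as $\rho\downarrow0$,
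\begin{equation}\label{E:blowup}
 w_\rho(\zeta):=\frac{w(s+\rho\zeta)-w(s)}\rho\ \longrightarrow\ c\Re\zeta+\partial_\pm w(s)\,|\Im\zeta|\qquad(\pm\Im\zeta>0)
\end{equation}
in $L^1_{\rm loc}(\C)$. The functions $\partial_\pm w$ are locally integrable, and $\kappa[w]:=\partial_+w+\partial_-w$ is the density of the part of $\Delta w$ that is absolutely continuous with respect to $ds$.
\end{lemma}

\begin{proof}
The statement is local and linear in $w$, and it is clear for harmonic functions. By the Riesz decomposition and symmetry, we may assume that $w(z)=\int\log|z-\tau|\,d\nu(\tau)$, where $\nu$ is a finite positive measure with compact support in the closed upper half-plane. Let $p$ be the density of its absolutely continuous part with respect to $ds$. By the differentiation theorem for measures, for almost every $s$ the measures $\rho^{-1}\nu(s+\rho\,\cdot)$ tend vaguely to $p(s)$ times the length measure on $\R$.

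In the lower half-plane, $2\partial_zw=\int(z-\tau)^{-1}d\nu(\tau)$ is analytic with nonnegative imaginary part. So it has a finite nontangential limit at almost every $s$. Also $w(s-i\rho)\downarrow w(s)$ by monotone convergence. Hence $w_\rho$ tends to a real linear function $L$, locally uniformly in the lower half-plane.

Since $w(s'+iy)\le w(s'-iy')$ whenever $y'\ge|y|$, the subharmonic functions $w_\rho$ are locally uniformly bounded above in $\C$. They are therefore relatively compact in $L^1_{\rm loc}$. Every limit equals $L$ in the lower half-plane, and its Laplacian is $2\pi p(s)$ times length on $\R$. So it is $L+2\pi p(s)\max(\Im\zeta,0)$. Finally, the integral of $|w_y|$ over any horizontal line in the lower half-plane is $\pi\nu(\C)$. By Fatou's lemma $\partial_-w$ is integrable, and so is $\partial_+w=2\pi p-\partial_-w$.
\end{proof}

Consider the countable class of functions generated from $G$ and the $u_\lambda$ by sums, differences, maxima and minima. Fix $s\ne1$ at which \eqref{E:blowup} holds for all of them. Almost every $s>0$ qualifies. We write $w\simeq w'$ if $w(s)=w'(s)$ and $\partial_\pm w(s)=\partial_\pm w'(s)$. Two rules follow from \eqref{E:blowup}.
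\begin{itemize}
\item If $w(s)<w'(s)$, then $\min(w,w')\simeq w$ and $\max(w,w')\simeq w'$.
\item If $w(s)=w'(s)$, then $\partial_\pm\min(w,w')=\min(\partial_\pm w,\partial_\pm w')$ at $s$, and likewise for the maximum. Indeed, the limit \eqref{E:blowup} for $\min(w,w')$ is the minimum of the two limits. It is linear in each half-plane, so $w$ and $w'$ have the same coefficient $c$.
\end{itemize}

Since $\ell_\alpha(s)=0$, the value $u_\lambda(s)$ depends only on the line $K\lambda$. By (A2), the larger of the values on two distinct lines is at least the value on any other line. So either all lines have the same value, or there is one \emph{exceptional line} whose value is smaller than the common value of all the others. If $K\lambda$ is exceptional and $\mu\notin K\lambda$, then (A2) and the first rule give
\begin{equation}\label{E:exceptional}
 u_{\alpha\mu+\beta\lambda}\simeq\ell_\alpha+u_\mu\qquad(\alpha,\beta\in K,\ \alpha\ne0).
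\end{equation}

\begin{lemma}\label{L:axis}
Let $\cF\subset K$ be finite. Then $\kappa[D_\cF](s)\ge0$, unless there is an exceptional line at $s$ of the form $K(1,r)$ with $r\notin\cF$.
\end{lemma}

\begin{proof}
All derivatives are taken at $s$. Put $\chi=1$ and $\Lambda_s=\Lambda$ if $s<1$, and put $\chi=0$ and $\Lambda_s=\cL^2$ if $s>1$. We have $\kappa[G]=-2\pi\chi$, $\partial_+\ell_\alpha=-2\pi\ord\alpha$ and $\partial_-\ell_\alpha=2\pi\deg\alpha$. By (A1),
\begin{equation}\label{E:kappa}
 \kappa[u_\lambda]\ge2\pi\chi\qquad\text{for }\lambda\in\Lambda_s\setminus\{0\}.
\end{equation}

Suppose first that there is an exceptional line, and that it is $Ke_2$ or $K(1,r)$ with $r\in\cF$. As $\cL$ is a principal ideal domain, $\Lambda_s$ has a basis $\lambda,\mu$ with $\lambda$ on this line. By \eqref{E:exceptional}, $F_{\lambda,\mu'}\simeq F_{\lambda,\mu}$ for every $\mu'\notin K\lambda$. A pair that does not involve the exceptional line gives a larger value at $s$. Hence $D_\cF\simeq F_{\lambda,\mu}$. The determinant $[\lambda,\mu]$ is a monomial times $(1-q)^\chi$, so $\kappa[\ell_{[\lambda,\mu]}]=2\pi\chi$. Now \eqref{E:kappa} gives
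\[
 \kappa[D_\cF]\ge4\pi\chi-2\pi\chi-2\pi\chi=0 .
\]

Suppose next that there is no exceptional line. By the second rule,
\begin{equation}\label{E:ultra}
 \partial_\pm u_{\lambda+\mu}\le\max(\partial_\pm u_\lambda,\partial_\pm u_\mu),
\end{equation}
and $\partial_\pm D_\cF=\partial_\pm F_{r_\pm}$ for some $r_\pm\in\cF$. Define $b_1,\dots,b_4$ by
\[
 2\pi(b_1,b_2,b_3,b_4)=\bigl(\partial_+u_{(1,r_+)},\ \partial_+u_{e_2},\ \partial_-u_{(1,r_-)},\ \partial_-u_{e_2}\bigr),
\]
and let $b$ be their sum. Then $\kappa[D_\cF]=2\pi(b-\chi)$. Assume that $b<\chi$, and choose $\rho$ with $(b+\chi)/2<\rho<\chi$. For $\tau\in[0,1]$ put
\[
 n_i=\lfloor\tau-b_i\rfloor\quad(i=1,2),\qquad n_i=\lfloor\rho-\tau-b_i\rfloor\quad(i=3,4).
\]
Consider the $\mathbb Q$-vector space of all $\lambda=(\alpha,\beta)\in\Lambda_s$ such that
\begin{equation}\label{E:box}
\begin{aligned}
 \ord\alpha&\ge-n_1, &\qquad \ord(\beta-\alpha r_+)&\ge-n_2,\\
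 \deg\alpha&\le n_3, &\qquad \deg(\beta-\alpha r_-)&\le n_4,
\end{aligned}
\end{equation}
where $\ord0=+\infty$ and $\deg0=-\infty$.

The Laurent polynomial $\alpha$ has at least $n_1+n_3+1$ free coefficients. Given $\alpha$, the coefficients of $\beta$ with exponent below $-n_2$ are prescribed by the expansion of $\alpha r_+$ at $0$. Those with exponent above $n_4$ are prescribed by the expansion of $\alpha r_-$ at $\infty$. This leaves $n_2+n_4+1$ free coefficients if that number is nonnegative, and otherwise it imposes $-(n_2+n_4+1)$ linear conditions on $\alpha$. Membership in $\Lambda_s$ imposes $\chi$ further conditions. So the dimension is at least
\[
 n_1+n_2+n_3+n_4+2-\chi .
\]
The mean of this number over $\tau\in[0,1]$ is $2\rho-b-\chi>0$. Hence for some $\tau$ there is a nonzero $\lambda\in\Lambda_s$ satisfying \eqref{E:box}. Writing $\lambda=\alpha(1,r_\pm)+(\beta-\alpha r_\pm)e_2$ and using \eqref{E:ultra}, we get $\partial_+u_\lambda\le2\pi\tau$ and $\partial_-u_\lambda\le2\pi(\rho-\tau)$. So $\kappa[u_\lambda]\le2\pi\rho<2\pi\chi$, which contradicts \eqref{E:kappa}.
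\end{proof}

\begin{lemma}\label{L:height}
Put $Z=\pi^{-1}\sum_{i=1,2}(|\partial_+u_{e_i}|+|\partial_-u_{e_i}|)$. If $K(1,r)$ is exceptional at $s$ and $r\notin K_n$, then $Z(s)>n$.
\end{lemma}

\begin{proof}
Write $r=\beta/\alpha$ with coprime nonzero polynomials, and complete $\lambda=(\alpha,\beta)$ to a basis $\lambda,\mu$ of $\cL^2$ with $[\lambda,\mu]=1$. Then $e_1\in-\beta\mu+K\lambda$ and $e_2\in\alpha\mu+K\lambda$. By \eqref{E:exceptional}, $u_{e_1}\simeq\ell_\beta+u_\mu$ and $u_{e_2}\simeq\ell_\alpha+u_\mu$. Since $\kappa[u_\mu]\ge0$, we obtain
\begin{gather*}
 2\pi(\deg\beta-\ord\beta)\le\kappa[u_{e_1}],\qquad 2\pi(\deg\alpha-\ord\alpha)\le\kappa[u_{e_2}],\\
 2\pi|\ord\alpha-\ord\beta|=|\partial_+u_{e_1}-\partial_+u_{e_2}| .
\end{gather*}
One of $\ord\alpha$ and $\ord\beta$ is zero. Hence $n<\max(\deg\alpha,\deg\beta)\le Z(s)$.
\end{proof}

\subsection{End of the proof}\label{s:end}

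\begin{proof}[Proof of Proposition \ref{P:main}]
For a finite set $\cF\subset K_n$, let $B_\cF$ be the set of those $s$ that have an exceptional line $K(1,r)$ with $r\notin\cF$. By Lemma \ref{L:finite}, the negative part of $\Delta D_\cF$ is absolutely continuous with respect to $ds$, with density at most $14\pi n$. By Lemmas \ref{L:blowup} and \ref{L:axis} it is carried by $B_\cF$. Thus
\[
 \Delta D_\cF\ge-14\pi n\,\mathbf 1_{B_\cF}\,ds .
\]
Let $\cF$ increase to the countable set $K_n$. The nonnegative functions $D_\cF$ decrease to $D_{K_n}$. By Lemma \ref{L:height}, the sets $B_\cF$ decrease to a subset of $\{Z>n\}$. Therefore
\[
 \Delta D_{K_n}\ge-14\pi\,Z\,\mathbf 1_{\{Z>n\}}\,ds .
\]
Since $Z$ is locally integrable, letting $n\to\infty$ gives $\Delta D\ge0$ in the sense of distributions in $\HH$.

By (A3) we have $0\le D\le F_{e_1,e_2}\le G$. As $G$ vanishes on $i\R$ and at infinity, the maximum principle shows that $D=0$ almost everywhere. In $\HH\setminus\R$ the function $D$ is a decreasing limit of subharmonic functions. So it is subharmonic there, and it vanishes at every point of that set.
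\end{proof}

\begin{proof}[Proof of Theorem \ref{T:S}]
Lemma \ref{L:limits} and Proposition \ref{P:main} give an admissible family $u$ with the $S$-property and with $D\ge0$ in $\HH$.

Two admissible families $v\le v'$ with the $S$-property are equal. Indeed, with the obvious notation, on $\HH\setminus\R$ we have
\[
 0\le v'_\xi-v_\xi\le F'_{\xi,\mu}-F_{\xi,\mu}\le F'_{\xi,\mu} ,
\]
and the infimum of the right side over $\mu$ is zero by \eqref{E:exchange}. Equality extends to the real axis by (A1) and (A2).

Now let $v$ be any admissible family. The family $\max(u_\lambda,v_\lambda)$ is admissible, and its defect is at least that of $u$. By Proposition \ref{P:main} it has the $S$-property, so it equals $u$. Hence $v\le u$. If $v$ has the $S$-property too, then $v=u$.
\end{proof}

\section{Proof of Theorem \ref{T:limit}}\label{s:proof2}

Part (a) follows from Lemma \ref{L:limits}, Proposition \ref{P:main} and the uniqueness in Theorem \ref{T:S}. It holds in the stronger form in which the Jost solutions are taken at points $(x_n,t_n)\to(x,t)$.

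For part (b) we must recover a coefficient at $z=\infty$ from local convergence. If $w\le0$ is subharmonic in $\HH$, then $z\mapsto-\int_\R w(z+iy)\,dy$ is superharmonic or identically infinite, and it depends only on $s=\Re z$. In the first case it is concave and nonnegative on $(0,\infty)$, hence continuous and nondecreasing. We denote its limit as $s\to\infty$ by $J(w)$. From \eqref{E:expansion} and \eqref{E:G} we find
\begin{equation}\label{E:flux}
 J(\eps\log|\Theta_{11}|)=\frac\pi2M_\eps,\qquad J(\eps\log|\Theta_{22}|)=\frac\pi2(2-M_\eps),\qquad J(-G)=\pi .
\end{equation}

\begin{lemma}\label{L:sum}
We have $J(u^-)+J(u^+)=\pi$.
\end{lemma}

\begin{proof}
The function $F_0=u^-+u^++G$ satisfies $0\le F_0\le G$. It is enough to show that $\int_\R F_0(s+iy)\,dy\to0$ along some sequence $s\to\infty$.

Let $y\ne0$, and suppose that $u_{e_1}(z)-u_{e_2}(z)\notin2\pi y\mathbb Z$. For $r\ne0$ we then have $u_{e_1}(z)\ne\ell_r(z)+u_{e_2}(z)$, and (A2) gives $u_{(1,r)}(z)\ge u_{e_1}(z)$. So $F_0(z)=D(z)=0$ by the $S$-property. Now
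\[
 u_{e_1}-u_{e_2}=2xs-4tsy+\pi y+u^--u^+,
\]
and $|u^--u^+|\le G\le2/s$ for $s\ge2$. Take $s\ge2$ with $4ts\in2\pi\mathbb Z$. Then $F_0(s+iy)\ne0$ with $y\ne0$ is possible only if
\[
 |2xs+k\pi y|\le2/s\qquad\text{for some odd integer }k .
\]
If $|k|\ge s$, this forces $|y|\le|x|+1$. The other values of $k$ give at most $s+1$ intervals, each of length at most $4/(\pi s)$. So $F_0(s+iy)$ vanishes outside a set of measure at most $2|x|+4$, and its integral is at most $(4|x|+8)/s$.
\end{proof}

Let $\eps_n\downarrow0$ and $(x_n,t_n)\to(x,t)$, and let $M_*\in[0,2]$ be a limit point of $M_{\eps_n}(x_n,t_n)$. Pass to a subsequence along which this limit exists and the convergence in part (a) holds almost everywhere. We have $|\Theta_{11}|\le\|m^-\|\le1$ and $|\Theta_{22}|\le\|m^+\|\le1$. Fatou's lemma on almost every vertical line, together with \eqref{E:flux}, gives
\[
 J(u^-)\le\frac\pi2M_*,\qquad J(u^+)\le\frac\pi2(2-M_*) .
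\]
By Lemma \ref{L:sum} both are equalities. Thus $M_{\eps_n}(x_n,t_n)\to\frac2\pi J(u^-)=M(x,t)$. Since the sequences were arbitrary, $M$ is continuous and the convergence is locally uniform. This proves Theorem \ref{T:limit}.

\section{Proof of Theorem \ref{T:gap}}\label{s:proof3}

In this section $\eps=1/N$ and $\tau=1+|t|$. The letter $C$ denotes absolute constants, and matrices carry the operator norm.

\subsection{A difference equation}

For $\eps=1/N$, formula \eqref{E:a} becomes $a=\prod_{j=0}^{N-1}(z-z_j)/(z+z_j)$. By \eqref{E:contractive}, $\Theta$ is then unitary on $i\R$, and so $\|\Theta\|\le1$ in $\HH$. The reflection $\Theta(z)=(\Theta(-\bar z)^*)^{-1}$ extends it to a rational function. It follows that
\[
 P(z)=\Theta(z)\prod_{j=0}^{N-1}(z+z_j)=z^NI+\cdots
\]
is a matrix polynomial. Since $-z_j=z_{2N-1-j}$, we have $\det P=\prod_{j=0}^{2N-1}(z-z_j)$.

The matrix $\Psi=Pe^{\theta\sigma_3/\eps}$ solves both Lax equations, and the reflection formula gives $\overline{\Psi(-\bar z)}=(-1)^N\sigma_2\Psi(z)\sigma_2$. By this symmetry and \eqref{E:norming}, the kernel of $\Psi(z_j)$ is spanned by $(1,(-1)^j)^T$ for all $0\le j\le2N-1$. For $j\ge1$, the matrix $\sigma_3$ therefore maps the kernel of $\Psi(z_j)$, which contains the columns of the residue of $\Psi^{-1}$, to the kernel of $\Psi(z_j+\eps)$. Put
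\begin{equation}\label{E:A}
 A(z)=\Psi(z+\eps)\sigma_3\Psi(z)^{-1}=P(z+\eps)\diag(e^\varphi,-e^{-\varphi})P(z)^{-1},
\end{equation}
where $\varphi=x+it(2z+\eps)$. We conclude that
\begin{equation}\label{E:B}
 B(z)=(z-z_0)A(z)\ \text{ is entire},\qquad \det B=-(z-z_0)(z+1+\eps/2).
\end{equation}
The entire function $\widetilde B=(z+\eps/2)B$ can be written as
\[
 \widetilde B(z)=(z-z_0)(z+1+\eps/2)\,\Theta(z+\eps)\diag(e^\varphi,-e^{-\varphi})\,\Theta(z)^{-1}.
\]
Since $\Re\varphi=x-2ty$, this gives
\begin{equation}\label{E:Baxis}
 \|\widetilde B(iy)\|\le(|y|+2)^2e^{|x-2ty|}.
\end{equation}

Let $p_1,p_2$ be the columns of $P$, and define
\[
 \Omega=P\sigma_3P^{-1}=\Psi\sigma_3\Psi^{-1},\qquad \omega=\log\frac{\|p_1\|\,\|p_2\|}{|\det P|}.
\]
In $1<|z|\le\infty$ the matrix $\Omega$ is analytic, with $\Omega(\infty)=\sigma_3$ and $\|\Omega\|\le2e^\omega$. The function $\omega$ is nonnegative and subharmonic there. It vanishes on $i\R$, and $\omega(-\bar z)=\omega(z)$. Our aim is to bound $\omega$ independently of $N$ outside a fixed disk.

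\subsection{Good points}

For $0<\delta<1/10$, call a point $z$ \emph{good} if
\begin{equation}\label{E:good}
 \|p_i(z+\eps)-p_i(z)\|\le\delta\|p_i(z)\|\quad(i=1,2),\qquad |\cosh\varphi|\ge2\delta\cosh\Re\varphi .
\end{equation}
The other points form an open set $\mathcal E$.

We use the following properties of analytic capacity $\gamma$, all of which can be found in \cite{TolsaBook}. A continuum has capacity at least one quarter of its diameter. A set covered by finitely many disks has capacity at most the sum of their radii. For Borel sets, $\gamma(\bigcup_iE_i)\le C\sum_i\gamma(E_i)$. Finally, for a finite positive measure $\nu$ with compact support, the Cauchy transform $\mathcal C\nu(z)=\int(z-w)^{-1}d\nu(w)$ satisfies
\begin{equation}\label{E:Tolsa}
 \gamma\bigl(\{z\notin\operatorname{supp}\nu:\ |\mathcal C\nu(z)|>\eta\}\bigr)\le C\,\nu(\C)/\eta,\qquad \eta>0 .
\end{equation}
The last two properties rest on Tolsa's theorem \cite{Tolsa} that $\gamma$ is comparable to $\gamma_+$.

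\begin{lemma}\label{L:good}
There are absolute constants $\delta$ and $r_0\ge2$ such that the following holds for $r\ge r_0$. The annulus $r\le|z|\le3r$ contains good points. If $w$ is subharmonic near this annulus and $w\le c$ at its good points, then $w\le c$ on $|z|=2r$.
\end{lemma}

\begin{proof}
Let $p$ be a nonzero entry of $P$. Let $\nu$ be the sum of the length measures on the segments $[\zeta-\eps,\zeta]$, where $\zeta$ runs through the zeros of $p$ with multiplicity. Then $\nu(\C)\le1$, and $p(z+\eps)/p(z)=\exp\mathcal C\nu(z)$ off these segments. This ratio is within $\delta$ of $1$ if $|\mathcal C\nu(z)|\le\delta/2$. So the first condition in \eqref{E:good} fails on a set of capacity at most $C/\delta$.

We have $|\cosh\varphi|^2=\sinh^2\Re\varphi+\cos^2\Im\varphi$. So the second condition can fail only if $\varphi$ is within $C\delta$ of a point $\pi i(k+\frac12)$, $k\in\mathbb Z$. For small $\delta$ this never happens if $t=0$. If $t\ne0$ and $|z|\le4r$, it requires $|k+\frac12|\le C|t|r$, and it confines $z$ to at most $C|t|r$ disks of radius $C\delta/|t|$.

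Thus every continuum in $\mathcal E\cap\{|z|\le4r\}$ has diameter at most $C(\delta^{-1}+\delta r)$. Choose first $\delta$ and then $r_0$ so that this is less than $r/2$ for $r\ge r_0$. The components of $\mathcal E$ are path connected. So a component that contains a point of $|z|=2r$ stays within distance $r/2$ of that point. Its boundary consists of good points of the annulus, and the maximum principle applies.
\end{proof}

\begin{lemma}\label{L:compare}
At a good point with $|z|>1$ we have
\begin{align}
 \|A\|&\le3e^\omega\cosh\Re\varphi,\label{E:upper}\\
 \delta e^\omega&\le2+\|A\|/\cosh\Re\varphi,\label{E:lower}\\
 \|A-cI\|&\ge\delta\cosh\Re\varphi\qquad\text{for all }c\in\C .\label{E:nonscalar}
\end{align}
\end{lemma}

\begin{proof}
The rows of $P^{-1}$ have norms $\|p_2\|/|\det P|$ and $\|p_1\|/|\det P|$, so \eqref{E:A} gives \eqref{E:upper}.

Let $n_1,n_2$ be unit vectors proportional to $p_1(z),p_2(z)$. Since $|\det(n_1,n_2)|=e^{-\omega}$, we can choose their phases so that $\|n_1-n_2\|\le2e^{-\omega}$. By \eqref{E:A} and \eqref{E:good},
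\[
 \|An_1-e^\varphi n_1\|\le\delta|e^\varphi|,\qquad \|An_2+e^{-\varphi}n_2\|\le\delta|e^{-\varphi}| .
\]
Hence
\[
 \|(A+e^{-\varphi}I)(n_1-n_2)\|\ge2|\cosh\varphi|-2\delta\cosh\Re\varphi\ge2\delta\cosh\Re\varphi ,
\]
which implies \eqref{E:lower}. Similarly,
\[
 2\|A-cI\|\ge|e^\varphi-c|+|e^{-\varphi}+c|-2\delta\cosh\Re\varphi\ge2\delta\cosh\Re\varphi .\qedhere
\]
\end{proof}

\subsection{Proof of part (a)}

Let $m$ be the maximum of $\omega$ on $|z|=2r_0$. Then $\omega\le m$ for $|z|\ge2r_0$. Let $L\ge2$, and let $C_L$ denote constants that depend only on $L$. By \eqref{E:upper} and Lemma \ref{L:good} with $r=Lr_0$,
\[
 \log\|\widetilde B\|\le|x|+C_L\tau+m\qquad\text{on }|z|=2Lr_0 .
\]
By \eqref{E:Baxis}, the same bound holds without the term $m$ on the vertical diameter of this circle. In the right half-disk, the harmonic measure of the semicircle is at most $C/L$ at points with $|z|\le3r_0$. Hence
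\[
 \log\|\widetilde B\|\le|x|+C_L\tau+Cm/L\qquad\text{for }z\in\HH,\ |z|\le3r_0 .
\]
For $r_0\le|z|\le3r_0$ we have $\|A\|\le\|\widetilde B\|$ and $\log\cosh\Re\varphi\ge|x|-C\tau$. So \eqref{E:lower} gives $\omega\le C_L\tau+Cm/L$ at the good points in the right half of this annulus. Apply Lemma \ref{L:good} to the subharmonic function that equals $\omega$ in $\HH$ and $0$ elsewhere. Using the symmetry of $\omega$, we get
\[
 m\le C_L\tau+Cm/L .
\]
Taking $L\ge2C$ and absorbing the last term, we conclude that
\begin{equation}\label{E:omega}
 \omega\le C\tau,\qquad \log\|\Omega\|\le C\tau\qquad\text{for }|z|\ge2r_0 .
\end{equation}

Since $\omega$ vanishes on $i\R$, comparison with harmonic measure in $\HH\cap\{|z|>2r_0\}$ improves this to $\omega\le C\tau/|z|$. Thus $\|\Omega\|\le2e$ for $|z|\ge C\tau$, and the coefficients of $\Omega=\sum_{j\ge0}\Omega_jz^{-j}$ satisfy
\begin{equation}\label{E:coefficients}
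 \|\Omega_j\|\le2e\,(C\tau)^j .
\end{equation}
We have $\eps\Omega_x=\mathcal U\Omega-\Omega\,\mathcal U$. The constant term of this equation shows that $\psi$ and $-\bar\psi$ are the off-diagonal entries of $\Omega_1$. This proves part (a).

The other terms express each $\eps\partial_x\Omega_j$ as a polynomial in the entries of $\Omega_1$, $\Omega_j$ and $\Omega_{j+1}$. By \eqref{E:coefficients} and \eqref{E:NLS}, every derivative $(\eps\partial_x)^i(\eps\partial_t)^j\psi$ is therefore bounded, uniformly in $N$ and $x$ and locally uniformly in $t$. This gives the relative compactness in part (c).

\subsection{Proof of parts (b) and (c)}

Fix $(x,t)$. From now on we indicate the dependence on $N$ by a subscript. By \eqref{E:upper}, \eqref{E:omega} and Lemma \ref{L:good},
\begin{equation}\label{E:Bbound}
 \log\|B_N\|\le|x|+C\tau r\qquad\text{for }|z|\le2r,\quad r\ge2r_0 .
\end{equation}
Let $\tilde\psi$ be any subsequential limit as in part (c). Along a further subsequence, $B_N\to B$ locally uniformly in $\C$, and $\Omega_N\to\Omega$ locally uniformly in $2r_0<|z|\le\infty$.

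From $B_N(z)\Omega_N(z)=\Omega_N(z+\eps)B_N(z)$ we see that $B$ commutes with $\Omega$. The eigenvalues of $\Omega$ are $\pm1$. Together with \eqref{E:B}, this gives
\begin{equation}\label{E:hb}
 B=hI+b\,\Omega,\qquad b^2=h^2+z^2-1 ,
\end{equation}
where $h=\frac12\tr B$ is entire and $b$ is analytic for $|z|>2r_0$. In particular $b^2$ and $b\,\Omega$ extend to entire functions.

\paragraph{Identification of $b^2$.}
By \eqref{E:coefficients} there is $r_1>2r_0$, independent of $N$, such that $\|\Omega_N-\sigma_3\|\le\frac12$ for $|z|\ge r_1$. The entries of $P=P_N$ satisfy
\[
 \frac{P_{11}P_{22}}{\det P}=\frac{1+(\Omega_N)_{11}}2,\qquad
 \frac{P_{21}}{P_{11}}=\frac{(\Omega_N)_{21}}{1+(\Omega_N)_{11}},\qquad
 \frac{P_{12}}{P_{22}}=\frac{-(\Omega_N)_{12}}{1+(\Omega_N)_{11}} .
\]
So the monic polynomials $P_{11}$ and $P_{22}$ have all their $N$ zeros in $|z|<r_1$. The functions $g_N=\frac1{2N}\log(P_{11}/P_{22})$, with $g_N(\infty)=0$, therefore form a normal family in $|z|>r_1$. There $|P_{11}/P_{22}|$ is comparable to $\|m^-\|/\|m^+\|$. By Theorem \ref{T:limit}(a), $g_N$ converges to a function $g$ with $\Re g=\frac12(u^--u^+)$ in $\HH\cap\{|z|>r_1\}$. By \eqref{E:expansion} and \eqref{E:M}, $g=(1-M)/(2z)+O(z^{-2})$.

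The vectors $p_1/P_{11}$ and $p_2/P_{22}$ converge locally uniformly to eigenvectors of $\Omega$ with eigenvalues $1$ and $-1$. Applying \eqref{E:A} to them, we find
\begin{align*}
 b+h&=(z-1)e^{\theta'(z)}\lim_N\frac{P_{11}(z+\eps)}{P_{11}(z)},\\
 b-h&=(z-1)e^{-\theta'(z)}\lim_N\frac{P_{22}(z+\eps)}{P_{22}(z)} .
\end{align*}
The quotient of these two functions is $e^{2\theta'+2g'}$, and their product is $z^2-1$ by \eqref{E:hb}. Hence
\[
 b^2=(z^2-1)\cosh^2(\theta'+g')=Q ,
\]
and $Q$ is entire.

\paragraph{Counting zeros.}
For each $N$ there is a good point in $3r_0\le|z|\le9r_0$. Let $z_*$ be a limit point of such points. Applying \eqref{E:nonscalar} with $c=\frac12\tr A$, and using \eqref{E:omega}, we get $\log|Q(z_*)|\ge2|x|-C\tau$. By \eqref{E:Bbound} and \eqref{E:hb}, $\log|Q|\le2|x|+C\tau$ for $|z|\le40r_0$. Jensen's formula for the disk $|z-z_*|\le30r_0$ shows that $Q$ has at most $C\tau$ zeros in $|z|\le2r_0$, counted with multiplicity.

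\paragraph{The polynomial $\Pi$.}
The matrix $\Omega/\Omega_{11}$ is a quotient of entire functions, because $b\,\Omega$ is entire and $b\not\equiv0$. It is also analytic at infinity, with value $\sigma_3$. So it is rational. Clearing denominators, we obtain a traceless matrix polynomial $\Pi=\sigma_3z^d+\cdots$ that is proportional to $\Omega$ and whose entries have no common zero. Put $R=-\det\Pi$.

For $|z|>2r_0$ we have $\Pi=\rho\,\Omega$, where $\rho=\frac12\tr(\Pi\Omega)$ is analytic and has no zeros. Since $R=\rho^2$, all zeros of $R$ lie in $|z|\le2r_0$. Moreover $b\,\Omega=k\Pi$ with $k$ meromorphic in $\C$, and $k$ has no poles because $\Pi$ does not vanish. Taking determinants gives $Q=k^2R$. Hence $\deg R\le C\tau$, and the zeros of odd order of $Q$ are those of $R$. This proves part (b).

Finally, let $\Phi(z;X,T)$ be the solution of the Lax equations for $\tilde\psi$ with $\Phi(z;0,0)=I$. It is entire in $z$. By continuous dependence on the coefficients,
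\[
 \Omega_N(z;x+X/N,t+T/N)\to\Phi\,\Omega\,\Phi^{-1}\qquad\text{for }|z|>2r_0 .
\]
By \eqref{E:omega}, this limit is analytic at infinity, with value $\sigma_3$. Therefore the entire function
\[
 \Pi(z;X,T):=\Phi\,\Pi\,\Phi^{-1}=\rho\,\Phi\,\Omega\,\Phi^{-1}
\]
is a polynomial with leading term $\sigma_3z^d$. It satisfies \eqref{E:finitegap}, and its determinant is $-R$. This proves part (c).

\section{Concluding remarks}

We have shown that the semiclassical limit of \eqref{E:NLS} exists for all times and is determined by an $S$-property. The argument uses no information about the number or position of the bands, which is why the caustics cause no difficulty. Where the steepest descent analysis of \cite{KMM,LM} applies, it gives more than Theorem \ref{T:gap}, namely the phases of the finite gap solution and an error estimate. We have not obtained these at general points, and we have not located the higher caustics.

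Theorem \ref{T:gap}(a) and (c) are proved only for $\eps=1/N$, because Section \ref{s:proof3} uses the polynomial $P$. The initial value $\sech x$ enters through the equal spacing of the eigenvalues and the alternating signs in \eqref{E:norming}. For other analytic bell-shaped data, $q$ would have to be replaced by the exponential of the Bohr--Sommerfeld phase. We expect Section \ref{s:proof1} to carry over to the soliton ensembles of \cite{KMM} when this phase is analytic in the whole half-plane. The case of a phase with singularities remains open.

\end{document}
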